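\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem{ques}[thm]{Question}

\newcommand{\abs}[1]{\lvert{#1}\rvert}
\newcommand{\code}[1]{\langle{#1}\rangle}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F_3}
\newcommand{\blank}{\mathsf x}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title[Divergence of periodic Morse geodesics]{Divergence of periodic Morse geodesics and of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Behrstock and Dru\c{t}u asked whether the divergence of a $\CAT(0)$ group can lie strictly between $r^m$ and $r^{m+1}$. We show that it can. For each real $\alpha\geq2$ satisfying a computability condition, which holds for all algebraic numbers, we construct a compact nonpositively curved square complex whose fundamental group has divergence $r^\alpha$, attained along a periodic Morse geodesic. The same condition exactly characterizes the exponents $\alpha\ge 2$ of periodic geodesics in cocompact $\CAT(0)$ cube complexes.
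\end{abstract}

\subjclass[2020]{20F65, 20F67}
\maketitle

\section{Introduction}

Let $\gamma$ be a bi-infinite geodesic in a geodesic space $X$. Its \emph{divergence} $\Div_\gamma(r)$ is the infimal length of a path from $\gamma(-r)$ to $\gamma(r)$ that avoids the open ball of radius $r$ about $\gamma(0)$. One calls $\gamma$ \emph{Morse} if quasi-geodesics with endpoints on $\gamma$ stay within a distance of $\gamma$ that depends only on their constants. When a group $G$ acts properly and cocompactly on $X$, we call $\gamma$ \emph{periodic} if it is an axis of an element of $G$.

For each integer $m\geq2$, Tran \cite{Tr} found a $\CAT(0)$ space with such an action that contains Morse geodesics of divergence $r^s$ for all $s\in[2,m]$. His non-integer exponents come from the aperiodicity of the geodesics, and they are not seen by the divergence of the group in the sense of Gersten \cite{Ge}. The following question was left open.

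\begin{ques}[Question 1.3, \cite{BD}]\label{q}
Is there a $\CAT(0)$ group whose divergence lies strictly between $r^m$ and $r^{m+1}$ for some integer $m$?
\end{ques}

There are only countably many $\CAT(0)$ groups, so only countably many exponents can occur for groups or for periodic geodesics. The relevant restriction turns out to be the following.

\begin{defn}\label{cert}
A real number $\alpha\ge2$ is \emph{certifiable} if there are a constant $A$ and a set $S$ of pairs of positive integers, which is in NP when both integers are written in unary, such that
\[k\geq An^\alpha\ \Longrightarrow\ (n,k)\in S\ \Longrightarrow\ k\geq n^\alpha/A.\]
\end{defn}

To find $n^\alpha$ within a constant factor, one needs $\alpha$ only within $1/\log n$. Hence $\alpha$ is certifiable whenever it can be computed within $2^{-l}$ in time $2^{O(2^l)}$. This covers all algebraic numbers $\alpha\ge2$, as well as $e$ and $\pi$.

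\begin{main}
For a real number $\alpha\geq2$ the following are equivalent.
\begin{enumerate}
\item The number $\alpha$ is certifiable.
\item Some group $G$ acts freely and cocompactly on a $\CAT(0)$ square complex $X$ such that
\begin{enumerate}
\item the divergence of $G$ is equivalent to $r^\alpha$;
\item $X$ contains a periodic Morse geodesic with divergence equivalent to $r^\alpha$;
\item for each real $s\in[2,\alpha]$, $X$ contains a Morse geodesic with divergence equivalent to $r^s$.
\end{enumerate}
\item Some group acts properly and cocompactly on a $\CAT(0)$ cube complex that contains a periodic geodesic with divergence equivalent to $r^\alpha$.
\end{enumerate}
\end{main}

Equivalence of functions is defined in Convention~\ref{conv}. Part (a) answers Question~\ref{q}, and part (c) for integer $\alpha$ is the theorem of \cite{Tr}. The construction is not limited to powers (see Proposition~\ref{mp}). For example, it also gives the following.

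\begin{thm}\label{logs}
For each integer $m\geq2$, each of $r^m\log r$ and $r^{m+1}/\log r$ is equivalent to the divergence of a group acting freely and cocompactly on a $\CAT(0)$ square complex, and to the divergence of a periodic Morse geodesic in that complex.
\end{thm}

Gersten \cite{Ge} gave a $\CAT(0)$ group of quadratic divergence. All integer degrees were obtained by Macura \cite{Ma}, Behrstock--Dru\c{t}u \cite{BD} and Dani--Thomas \cite{DT}. The closest results to ours are those of Brady--Tran. They realized $r^m\log r$ and a dense set of exponents by finitely presented groups and their periodic geodesics \cite{BT1}, and then by finitely presented subgroups of $\CAT(0)$ groups \cite{BT2}. Those groups are not $\CAT(0)$, and \cite[Question 1.1]{BT2} asks whether the divergence of a $\CAT(0)$ group can be anything other than polynomial or exponential. We know of no earlier example. The role of complexity in our theorem parallels its role for Dehn functions in the work of Sapir--Birget--Rips \cite{SBR}.

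As in \cite{BT1,BT2}, we first produce two periodic rays whose divergence is between linear and quadratic, and then raise the degree with the iterated HNN extensions of Gersten and Macura. Brady and Tran use subgroup distortion for the first step. We use the parallel set of a periodic line instead. In our complex this set is the product of the line with a tree, and the tree records the computations of a machine. The rate at which the machine can acquire memory determines how hard it is to get away from the parallel set. The memory is stored by a linear recurrence over $\FF$. Recurrences of this kind underlie the bireversible lamplighter automata of \cite{BDR,SS}, and the passage from automata and tilings to square complexes goes back to \cite{Wi,KP,GM}. Part (c) uses the idea from \cite{Tr} of inserting a costly letter sparsely into a geodesic.

All our examples have polynomially bounded divergence. We do not decide whether a $\CAT(0)$ group can have superpolynomial but subexponential divergence, or whether one space can serve for all $s\geq2$ in (c). Also, we prove that certifiability is necessary only in the setting of (3).

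\section{CAT(0) square complexes}

\begin{conv}\label{conv}
We write $g\preceq g'$ if $g(r)\leq g'(Ar)+Ar$ for some constant $A$ and all large $r$. The functions are \emph{equivalent} if $g\preceq g'\preceq g$. We write $g\lesssim g'$ if $g(r)\leq Ag'(r)$ for some $A$ and all large $r$, and $g\asymp g'$ if $g\lesssim g'\lesssim g$. If $g\asymp g'$ and $g'(r)/r^2$ is nondecreasing, then $g$ and $g'$ are equivalent.

Fix a base point in a geodesic space. For $0<\epsilon\leq1$, let $\Delta_\epsilon(r)$ be the supremum of the finite distances between points of the sphere of radius $r$, measured in the length metric outside the open ball of radius $\epsilon r$. The \emph{divergence of the space} is equivalent to $g$ if $\Delta_\epsilon$ is equivalent to $g$ for all small $\epsilon$. It is a quasi-isometry invariant \cite{Ge}, and so it is defined for finitely generated groups.
\end{conv}

The \emph{link} of a vertex $p$ of a square complex has a vertex for each half-edge at $p$ and an edge for each corner of a square at $p$. Two half-edges are \emph{adjacent} if they are joined in the link. For an oriented edge $e$, we write $e^+$ and $e^-$ for its half-edges at its initial and terminal vertex. The complex is \emph{nonpositively curved} if its links have no cycles of length less than $4$. Its universal cover $X$ is then $\CAT(0)$. Edges and half-edges of $X$ carry the names of their images.

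\begin{rem}\label{metric}
We work with edge paths and the edge-path metric $d$. A path \emph{avoids} $B(p,r)$ if all its vertices have distance at least $r$ from $p$. On vertices, $d$ and the $\CAT(0)$ metric differ by a factor of at most $\sqrt2$, and any path between vertices is uniformly close to an edge path of comparable length. The functions in our theorems change by a bounded factor when $r$ is doubled, so it suffices to prove the estimates for $d$.
\end{rem}

A vertex $x$ is \emph{behind} a half-edge $e$ at $p$ if the hyperplane dual to $e$ separates $x$ from $p$, or equivalently, if some geodesic from $p$ to $x$ begins with $e$. Let $\dir_p(x)$ be the set of these half-edges. We use the following standard facts (see \cite{Sa,Ha}).

\begin{enumerate}
\item[(F1)] The distance between two vertices is the number of hyperplanes separating them. The vertices on one side of a hyperplane span a convex subcomplex. The \emph{carrier} of a hyperplane, which is the union of the cells it meets, is convex and is the product of a tree with $[0,1]$.
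\item[(F2)] Let $D$ be a convex subcomplex. Each vertex $x$ has a unique nearest vertex $\pi(x)\in D$, and $d(x,p)=d(x,\pi(x))+d(\pi(x),p)$ for $p\in D$. A hyperplane separates $x$ from $\pi(x)$ if and only if it separates $x$ from $D$. It separates $\pi(x)$ from $\pi(y)$ if and only if it meets $D$ and separates $x$ from $y$.
\item[(F3)] A combinatorial map of nonpositively curved square complexes that embeds each link as a full subgraph lifts to an embedding of universal covers with convex image.
\item[(F4)] If $x\neq p$, then $\dir_p(x)$ consists of one half-edge or of two adjacent ones.
\end{enumerate}

In particular, for $p\in D$ we have $\pi(x)=p$ exactly when $\dir_p(x)$ contains no half-edge of $D$.

\begin{defn}
A \emph{ladder on $D$} is a subcomplex $[0,l]\times[0,1]$, with $l\geq0$, whose \emph{side} $[0,l]\times\{0\}$ is a geodesic in $D$ and none of whose \emph{rungs} $\{i\}\times[0,1]$ lies in $D$. We regard a rung as a half-edge at its endpoint on the side.
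\end{defn}

\begin{lem}\label{ladder}
Let $D$ be a convex subcomplex and let $x,y$ be vertices.
\begin{enumerate}
\item If $x$ is behind a half-edge $e\not\subset D$ at a vertex $p\in D$, then $e$ is the first rung of a ladder on $D$ whose side runs from $p$ to $\pi(x)$.
\item If $d(x,y)<d(x,D)$, then $x$ and $y$ are behind a common half-edge at $\pi(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By convexity the hyperplane dual to $e$ misses $D$, so it separates $x$ from $\pi(x)$. If $\pi(x)$ were outside its carrier, another hyperplane would separate $\pi(x)$ from the carrier, and hence from both $p$ and $x$. This contradicts (F2). So $p$ and $\pi(x)$ lie on the same side of the carrier, which contains the required ladder.

(2) Some hyperplane separates $x$ from $D$ but not from $y$. Take a shortest path from $\pi(x)$ to the side of this hyperplane containing $x$ and $y$. By (F2), all vertices on that side are behind the first half-edge of the path.
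\end{proof}

\begin{lem}\label{exit}
Let $U$ be a set of half-edges at $p$, and let $\sigma$ be a path from $x$ to $y$ missing $p$. Suppose that $\dir_p(x)$ meets $U$ and $\dir_p(y)$ does not. Then $\sigma$ has a vertex $x'$ with $\dir_p(x')=\{e\}$, where $e\notin U$ is adjacent to an element of $U$.
\end{lem}

\begin{proof}
Along each edge of $\sigma$, the set $\dir_p$ gains or loses at most one element. Take the first vertex at which it misses $U$ and apply (F4).
\end{proof}

\begin{lem}\label{cut}
Let $\gamma$ be a bi-infinite geodesic with convex image, and let $\sigma$ be a path whose endpoints project to $\gamma(i_0)$ and $\gamma(i_1)$. For $i_0<i<i_1$ there are subpaths $\sigma_i$, with one endpoint behind each of the two half-edges of $\gamma$ at $\gamma(i)$, such that $\sum\abs{\sigma_i}\leq2\abs\sigma$.
\end{lem}

\begin{proof}
The projection moves by at most one along each edge. So we can choose $\sigma_i$ with its endpoints projecting to $\gamma(i-1)$ and $\gamma(i+1)$, and its other vertices to $\gamma(i)$. An edge of $\sigma$ lies in at most two such subpaths.
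\end{proof}

\section{Sweeping machines}

\begin{defn}
A \emph{sweeping machine} $M$ consists of a finite alphabet $\Sigma$ with a blank letter $\blank$, a finite set $Q$ of states with an initial state $q_1$, a halting state $h\notin Q$, and maps
\[\phi\colon Q\times\Sigma\to Q\times\Sigma,\qquad \nu\colon Q\to Q\cup\{h\}.\]
In one \emph{pass}, $M$ reads a word from left to right, using $\phi$ to change its state and rewrite each letter, and then applies $\nu$ to its state. It starts in state $q_1$ and makes passes until its state is $h$. It \emph{accepts} if the word is then a power of $\blank$.

We require that, for each $j\geq1$, some word of length $3^j$ is accepted. Let $N_j$ be the least number of passes in an accepting run on a word of this length, and let $r_j=\sum_{i=1}^j3^iN_i$. Define $f_M$ to be the continuous function on $[0,\infty)$ with $f_M(0)=0$ and with slope $3^{-j}$ on $[r_{j-1},r_j]$. It is increasing and concave, and $f_M(r_j)=N_1+\dots+N_j$.
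\end{defn}

\begin{lem}\label{program}
Let $\alpha=m+\beta$ be certifiable, where $m$ is an integer and $0<\beta<1$. Then $f_M(r)\asymp r^\beta$ for some sweeping machine $M$. There are also machines with $f_M(r)\asymp\log r$ and with $f_M(r)\asymp r/\log r$.
\end{lem}

\begin{proof}
We may use several tracks on the word. One pass can increment a counter written with its least significant digit first, and notice overflow. One pass can also perform a step of a one-tape Turing machine, if we let the simulated tape drift one cell to the right, because the new content of a cell depends only on that cell and its two neighbors.

Put $\theta=\beta/(1-\beta)$. It suffices to arrange $N_j\asymp3^{\theta j}$, since then $r_j\asymp3^{(1+\theta)j}$ and $f_M(r_j)\asymp r_j^\beta$. Let $S$ be as in Definition~\ref{cert} and let $B$ be a large integer. Call $i\ge 0$ \emph{good for $j$} if
\[(3^{p},3^{mp+p'})\in S,\qquad\text{where } p=\lfloor(i+j)/B\rfloor,\quad p'=\lfloor i/B\rfloor.\]
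We have $mp+p'-\alpha p=(1-\beta)(i-\theta j)/B+O(1)$. So there is a constant $B'$ such that every good $i$ is at least $\theta j-B'$, and $i_j=\lceil\theta j+B'\rceil$ is good. For $i=i_j$ and large $j$, both entries of the pair are at most $3^{(m+1)(\theta+2)j/B}$. Since $S$ is in NP, we can fix $B$ so that, for $j$ at least some $j_0$, a deterministic Turing machine given $i_j$, $j$ and a suitable certificate verifies goodness in at most $3^{j\min\{\theta,1/2\}}$ steps. Increasing $j_0$, we may assume that these data and the drifting simulation fit into $3^j$ cells.

The machine $M$ blanks out and accepts words shorter than $3^{j_0}$. On a word of length $3^j$ with $j\ge j_0$, it first checks that the word consists of a number $i$ in unary, a proposed certificate, and blanks. It finds $j$ in $O(j)$ passes, by marking all cells and repeatedly erasing two of every three marks. It then simulates the verification that $i$ is good. If a check fails or space runs out, it never halts. Otherwise it runs a ternary counter with $i$ digits until overflow, blanks out the word, and halts. Every accepting run has at least $3^i\gtrsim3^{\theta j}$ passes, and some accepting run with $i=i_j$ has $O(3^{\theta j})$ passes.

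A machine that blanks out every word and halts has $N_j=1$, so $f_M\asymp\log r$. A machine that first resets the whole word and runs it as a binary counter has $N_j\asymp2^{3^j}$. The slope of $f_M$ at $r$ is then $\asymp1/\log r$, so $f_M\asymp r/\log r$.
\end{proof}

The rest of this section proves the next proposition, which contains all that we shall need to know about the complex attached to a machine. A square complex is \emph{VH} if its edges are divided into vertical and horizontal ones, alternating around each square.

\begin{prop}\label{base}
Let $f=f_M$ for a sweeping machine $M$, or let $f\equiv1$. There are a compact connected nonpositively curved VH complex $Z$, a vertex $o$, a set $T$ of horizontal edges, and a convex subcomplex $P=C\times\RR$ of the universal cover $\widetilde Z$ containing a lift $\tilde o=(v_0,0)$ of $o$, where $C$ is a horizontal tree and $\RR$ is vertical, with the following properties.
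\begin{enumerate}
\item Every vertex of $Z$ lies on a vertical edge. The only vertical edge at $o$ is a loop $s_0$.
\item There is a ray $\eta$ in $C\times\{0\}$ from $\tilde o$ such that all but $O(f(r))$ of its first $r$ edges are $T$-edges.
\item There is a constant $A$ such that
\[\bigl|f(d(\tilde o,p))-f(d(\tilde o,p'))\bigr|\leq A\]
whenever $p,p'$ are the endpoints of a geodesic in $P$ that consists of $T$-edges or is the side of a ladder on $P$ in $\widetilde Z$.
\end{enumerate}
\end{prop}

For $f\equiv1$, take a torus with one square, let $T$ consist of its horizontal edge, and let $P=\widetilde Z$. From now on in this section, fix $M$ and let $f=f_M$.

We first encode words as periodic functions. Let $W$ be the vector space over $\FF$ with basis $\Sigma$, and let $\varepsilon\colon W\to\FF$ be the sum of the coordinates. Define $E_k\colon\ZZ\to\FF$ by
\[\Bigl(\frac{1+t}{1-t}\Bigr)^y=\sum_{k\geq0}E_k(y)t^k\quad\text{in }\FF[[t]].\]
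For a word $L=c_0\cdots c_{l-1}$, let $\code L\colon\ZZ\to W$ be the function $\sum_{k<l}E_kc_k$. Let $\tp(L)=c_0$, with $\tp(\emptyset)=0$. The letter $H$ always denotes a power of $3$. Let $\delta_H\colon\ZZ\to\FF$ be the $H$-periodic function with $\delta_H(y)=(-1)^y$ for $0\leq y<H$. Note that $\delta_H(y-1)=\delta_H(y)$ exactly when $H$ divides $y$.

\begin{lem}\label{coding}
Let $L$ be a word and $c$ a letter.
\begin{enumerate}
\item $\code L(0)=\tp(L)$, and $\code L$ is $H$-periodic if $\abs L\leq H$.
\item $\code{cL}(y+1)-\code{cL}(y)=\code L(y+1)+\code L(y)$ for all $y$.
\item The function $\code L$ determines $L$.
\item If $\abs L=H$, then $\varepsilon\circ\code L=\delta_H$. In particular $\code{\blank^H}=\delta_H\blank$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g=(1+t)/(1-t)$. In characteristic $3$ we have $(1\pm t)^H\equiv1$ modulo $t^H$. Hence $g^H\equiv1$, which gives (1). Comparing coefficients in $(1-t)g^{y+1}=(1+t)g^y$ gives (2). A function of odd period is determined by the sums of its consecutive values. So $\code{cL}$ determines $c$ and $\code L$, and (3) follows by induction. Finally, for $0\leq y<H$ the sum $\sum_{k<H}E_k(y)$ is the coefficient of $t^{H-1}$ in
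\[g^y/(1-t)\equiv(1+t)^y(1-t)^{H-1-y}\pmod{t^H}.\]
This is the leading coefficient $(-1)^{H-1-y}=(-1)^y$, which gives (4).
\end{proof}

We build $Z$ as a graph of graphs. Let $V=\FF\times W\times W$. The coordinates of $v=(\mu,\lambda,\rho)\in V$ are called the \emph{marker}, the \emph{left stack} and the \emph{right stack}. Let $K$ be the directed graph with vertex set $V$ and one edge $(v,\hat v)$ for each ordered pair, including the pairs with $\hat v=v$.

We enlarge the set of states $Q\cup\{h\}$ by new states $\star,a_0,a_1,a_2$ and a state $\bar q$ for each $q\in Q\cup\{a_0\}$. Put $\nu(a_0)=q_1$. Let $K_\star$ be a single directed loop $s_0$ with vertex $o$, and let $K_q$ be a copy of $K$ for every other state $q$.

A \emph{rule} from $q$ to $q'$ is a finite directed graph $\Theta$ with two direction-preserving immersions (locally injective graph maps) $\Theta\to K_q$ and $\Theta\to K_{q'}$. We use four kinds.

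\smallskip
\emph{The start rule.} Here $\Theta$ is a loop, mapped to $s_0$ and to the loop at $(1,\blank,0)$.

\smallskip
\emph{Tests.} Here $\Theta$ is the full subgraph of $K$ on one of the subspaces
\[V_1=\{\lambda=0,\ \mu=\varepsilon(\rho)\},\qquad V_2=\{\rho=0\},\]
and both maps are inclusions.

\smallskip
\emph{Stack rules.} A \emph{stack instruction} tells each stack to stay, to push a given letter, or to pop a given letter. For each stack that does not stay, choose also an element $c'\in\Sigma\cup\{0\}$. Each choice gives one rule. Its vertices are the pairs $(v,v')\in V^2$ that agree in the marker and in any stack that stays, and its two maps are the projections. There is an edge from $(v,v')$ to $(\hat v,\hat v')$ when each moving stack satisfies its condition. For pushing $c$ on the right stack, the condition is
\begin{equation}\label{push}
\hat\rho'-\rho'=\hat\rho+\rho,\qquad\text{and if $\hat\mu=\mu$, then $\hat\rho'=c$ and $\hat\rho=c'$.}
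\end{equation}
For popping $c$, exchange the roles of $(v,\hat v)$ and $(v',\hat v')$. For the left stack, replace $\rho$ by $\lambda$. Any three of $v,v',\hat v,\hat v'$ determine the fourth, so both maps are immersions.

\smallskip
\emph{The tripling rule.} The vertices are the pairs $(\mu,\iota)\in\{\pm1\}\times\ZZ/3$. From $(\mu,\iota)$ there are edges to $(\mu,\iota+1)$ and to $(-\mu,\iota)$. The two maps send $(\mu,\iota)$ to
\[(\mu,\mu\blank,0)\qquad\text{and}\qquad(\delta_3(\iota)\mu,\mu\blank,0).\]
Each image determines $\mu$, so both maps are immersions.

\smallskip
The complete list of rules is the following, where $c$ ranges over $\Sigma$.
\begin{center}
\begin{tabular}{lll}
start & $\star\to h$ & the start rule\\[3pt]
tripling & $h\to a_0$ & the tripling rule\\[3pt]
guess & $a_0\to a_1$ & pop $\blank$ on the left, push $c$ on the right\\
 & $a_1\to a_2$, \ $a_2\to a_0$ & push $c$ on the right\\[3pt]
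work & $q\to q'$ & pop $c$ on the left, push $c^*$ on the right,\\
 & & \quad where $q\in Q$ and $\phi(q,c)=(q',c^*)$\\[3pt]
rewind & $q\to\bar q$ & test $V_1$, where $q\in Q\cup\{a_0\}$\\
 & $\bar q\to\bar q$ & pop $c$ on the right, push $c$ on the left\\
 & $\bar q\to\nu(q)$ & test $V_2$
\end{tabular}
\end{center}

For each rule, glue $[0,1]\times\Theta$ to $\bigsqcup K_q$ by its two maps. Let $Z$ be the component containing $o$. Edges of the $K_q$ are vertical, and the others are horizontal. The links are bipartite, and they have no double edges because the maps are immersions. So $Z$ is nonpositively curved. Let $T$ be the set of horizontal edges coming from stack rules.

A \emph{configuration} in state $q$ is a directed edge path $\RR\to K_q$ with vertices at the integers. For $q\neq\star$ this is just a function $\ZZ\to V$. A \emph{move} is such a path in the graph $\Theta$ of a rule, and it leads from its first image to its second. Configurations and moves form a directed graph. Let $C$ be the universal cover of the component containing the unique configuration in state $\star$, and let $v_0$ be a lift of that configuration.

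Configurations are maps $\RR\to Z$, and moves are maps $[0,1]\times\RR\to Z$. Together they give a map $C\times\RR\to Z$. Paths lift uniquely under immersions, so two moves of the same rule with the same source, or the same target, coincide if they agree at one integer. Hence the map is injective on links. The links of $C\times\RR$ are complete bipartite, so their images are full. By (F3), $C\times\RR$ embeds as a convex subcomplex $P\subset\widetilde Z$.

\begin{defn}
A configuration in a state $q\neq\star$ is \emph{standard}, of type $(q,H,L,R)$, if it is a translate of the function $(\delta_H,\code L,\code R)$ and the following holds. If $q$ is $a_0$, $a_1$ or $a_2$, then $L$ is a power of $\blank$ and $3\abs L+\abs R$ equals $H$, $H-2$ or $H-1$ respectively. Otherwise $\abs L+\abs R=H$. We call $H$ the \emph{capacity}. The configuration in state $\star$ is also called standard, with capacity $1$.
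\end{defn}

\begin{lem}\label{moves}
If one end of a move is standard, then so is the other. The moves between standard configurations are as follows.
\begin{enumerate}
\item A stack instruction gives one move whenever the letter to be popped, if any, is first in its word. It deletes that letter and prefixes the pushed letter to its word.
\item Test $V_1$ gives one move when $L=\emptyset$, and test $V_2$ gives one when $R=\emptyset$. They change only the state.
\item Tripling gives three moves from each configuration of type $(h,H,\blank^H,\emptyset)$. Each configuration of type $(a_0,3H,\blank^H,\emptyset)$ is the target of exactly one of these moves, and there are no other targets.
\item The start rule gives one move, with target of type $(h,1,\blank,\emptyset)$.
\end{enumerate}
\end{lem}

\begin{proof}
After translating, we may assume that the standard end has marker $\delta_H$. For functions $\rho,\rho'\colon\ZZ\to W$, condition \eqref{push} then says that
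\[\rho'(y+1)-\rho'(y)=\rho(y+1)+\rho(y)\ \text{ on }\ZZ,\qquad \rho'=c\text{ and }\rho=c'\ \text{ on }H\ZZ.\]
Suppose that $\rho=\code R$ with $\abs R<H$. By Lemma~\ref{coding}, these equations hold exactly when $c'=\tp(R)$ and $\rho'=\code{cR}$. Suppose instead that $\rho'=\code{R'}$ with $\abs{R'}\leq H$. The equations force $R'=cR$ for some $R$, and $\rho(y)=\code R(y)+(-1)^yw$ for some $w\in W$. Since $\rho(0)=\rho(H)$ and $H$ is odd, $w=0$. So in either direction each moving stack behaves as stated in (1). The length conditions ensure that a word receiving a letter has fewer than $H$ letters, and each listed instruction preserves the conditions on $L$ and $R$ in both directions. This proves (1).

At either end of a test $V_1$, the condition $L=\emptyset$ implies $\abs R=H$. The equation $\mu=\varepsilon(\rho)$ then holds by Lemma~\ref{coding}(4). This gives (2).

A standard source of a tripling move has $\code L=\delta_H\blank$ and $\code R=0$, so its type is $(h,H,\blank^H,\emptyset)$. It has three lifts to $\Theta$, given by $\iota(y)=\lfloor y/H\rfloor+\iota_0$. Their targets have left stack $\delta_H\blank$ and marker
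\[\delta_3(\iota(y))\delta_H(y)=\delta_{3H}(y+\iota_0H),\]
so they are distinct and standard. Conversely, a standard target of capacity $H$ has $R=\emptyset$, and hence $L=\blank^{H/3}$. Its left stack shows that the source is $(\delta_{H/3},\delta_{H/3}\blank,0)$. This proves (3), and (4) is immediate.
\end{proof}

Thus all vertices of $C$ are standard. A vertex in a state $\bar q$ has exactly one incoming and one outgoing edge. These vertices are the interior vertices of directed paths consisting of a test $V_1$, then $H$ stack moves, then a test $V_2$. We call such a path a \emph{full rewind}. A pass of $M$ on a word of length $H$ corresponds to $H$ work edges followed by a full rewind.

\begin{lem}\label{distance}
If $v\in C$ has capacity $3^j$ with $j\ge1$, then $d(v_0,v)\geq r_{j-1}$.
\end{lem}

\begin{proof}
Let $1\leq i<j$. On the geodesic from $v_0$ to $v$, consider the first edge that raises the capacity to $3^{i+1}$, and the last tripling edge before it. The segment between them has capacity $3^i$ and runs from state $a_0$ to a vertex of type $(h,3^i,\blank^{3^i},\emptyset)$. It must pass through the state $\bar a_0$. After its last vertex in that state, it starts from a vertex of type $(q_1,3^i,L,\emptyset)$ and uses only work edges and rewind edges for $q\in Q$.

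Each vertex has at most one outgoing edge of these kinds, and vertices in state $h$ have none. A geodesic that traverses one such edge backwards must therefore continue backwards, and cannot end in state $h$. (This is Post's argument \cite{Po}.) So our path is directed, and it describes an accepting run on $L$. Its length is at least $3^iN_i$. Now sum over $i$.
\end{proof}

\begin{lem}\label{short}
A geodesic in $C$ that contains no full rewind has length at most $20H$, where $H$ is the least capacity of its vertices.
\end{lem}

\begin{proof}
Apart from a portion of a full rewind at each end, the geodesic has no rewind edges. Its middle part consists either of work edges, or of start, tripling and guess edges, since these two classes involve disjoint sets of states. Each vertex has at most one outgoing edge of the first class and at most one incoming edge of the second. Hence the middle part is a union of two directed paths, possibly trivial, with a common terminal vertex in the first case and a common initial vertex in the second.

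A directed path of work edges has length at most $H$. A directed path of the second class has at most one start edge, then at most one tripling edge, and then guess edges, each of which lengthens $R$. So all capacities on the geodesic are at most $3H$, and each of its four portions has length at most $3H+2\le 5H$.
\end{proof}

\begin{lem}\label{pieces}
There is a constant $A$ with the following property. Let $\omega$ be a geodesic in $P$ that consists of $T$-edges or is the side of a ladder on $P$ in $\widetilde Z$. Then $\abs\omega\leq AH$, where $H$ is the capacity at any vertex of $\omega$.
\end{lem}

\begin{proof}
A path of $T$-edges crosses no test, so Lemma~\ref{short} applies to it.

Suppose that $\omega$ is the side of a ladder with horizontal rungs. Then $\omega$ lies in a line $\{v\}\times\RR$, whose configuration is $H$-periodic. The ladder is a lift of a segment of this configuration to the graph $\Theta$ of some rule. If $\abs\omega\geq mH$, where $m$ is the number of vertices of $\Theta$, then the lift visits the same vertex at two heights congruent modulo $H$. Repeating the resulting closed path gives a lift of the whole configuration, that is, a move at $v$. Its strip lies in $P$ and contains a rung, a contradiction. So $\abs\omega<mH$.

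Suppose finally that the rungs are vertical. Then $\omega\subset C\times\{y\}$ for some $y$, and the rungs all point up or all point down. At each vertex of $\omega$, compare the rung with the vertical edge of $P$ pointing the same way. Their far endpoints have labels in $V$. Let $\xi\in V$ be the difference of these labels. It is nonzero because the rung is not in $P$. (No vertex of $\omega$ is in state $\star$, where both vertical half-edges lie in $P$.)

Across an edge of a stack rule, each of the three coordinates of $\xi$ is preserved up to sign, by \eqref{push}. Across an edge of a test $V_i$, the vector $\xi$ is preserved and belongs to $V_i$. If $\omega$ contained a full rewind, the test $V_2$ would show that the right stack coordinate of $\xi$ vanishes along it. The test $V_1$ would then give $\xi=0$. So $\omega$ contains no full rewind, and Lemma~\ref{short} applies.
\end{proof}

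\begin{proof}[Proof of Proposition~\ref{base}]
Property (1) holds by construction.

For (2), let $\eta$ begin with the start edge. For $j=1,2,\dots$ in turn, let it triple the capacity to $3^j$, guess a word accepted in $N_j$ passes, rewind, and follow the accepting run. This path is directed, so it is a geodesic in the tree $C$. Each pass at capacity $3^j$ takes at least $3^j$ edges, so at most $f(r)$ passes are completed within the first $r$ edges. At most five edges outside $T$ occur before the first completion or between consecutive completions. This proves (2).

For (3), assume that $d(\tilde o,p)\leq d(\tilde o,p')$, and let $H$ be the capacity at $p$. By Lemma~\ref{distance}, the slope of $f$ is at most $1/H$ beyond $d(\tilde o,p)$. By Lemma~\ref{pieces}, $d(p,p')\leq AH$. So the two values of $f$ differ by at most $A$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{prop}\label{mp}
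Let $f=f_M$ for a sweeping machine $M$, or let $f\equiv1$. Let $n\geq1$ be an integer. There is a compact nonpositively curved square complex whose universal cover $X$ has divergence equivalent to $r^{n+1}f(r)$ and contains a periodic Morse geodesic with that divergence. Moreover, $X$ contains Morse geodesics with divergence equivalent to $r^2$, and to $r^{k+\tau}f(r)$ for every integer $1\leq k\leq n$ and every $\tau\in(0,1]$.
\end{prop}

Fix $f$ and $n$, and take $Z,o,T,P,\eta,s_0$ from Proposition~\ref{base}. Orient the edges of $Z$. We shall often use that $f$ is nondecreasing and $f(2r)\leq2f(r)$.

Given an oriented edge $e$ and loops $c,c'$ at its initial and terminal vertices, to \emph{join $c$ to $c'$ along $e$} is to attach a square with boundary $c\,e\,c'^{-1}e^{-1}$. In the links this makes $e^+$ adjacent to $c^\pm$ and $e^-$ adjacent to $c'^\pm$.

\begin{defn}
Add to $Z$ loops $u,s_1,\dots,s_n$ at $o$, and one loop, called $z$, at every vertex. Let $Y$ be the complex obtained from this as follows.
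\begin{enumerate}
\item Along each edge in $T$, join $z$ to $z$.
\item For each other edge $e$ of $Z$, and for $e=u$, add two new loops $b_e$ and $b_e'$ at the initial and terminal vertex of $e$. Join $b_e$ to $b_e'$ along $e$. We call these new loops \emph{$b$-loops}.
\item Along each $b$-loop, join $z$ to $z$.
\item For $1\leq k\leq n$, join $s_{k-1}$ to $z$ along $s_k$.
\end{enumerate}
Let $X$ be the universal cover of $Y$.
\end{defn}

A link of $Y$ is obtained from a link of $Z$ by adding vertices in the following order. First come $u^\pm$, with no neighbors so far, and $z^\pm$, adjacent to the half-edges of $T$-edges. Next come the half-edges of $b$-loops, each adjacent to $z^\pm$ and to one half-edge of $u$ or of an edge of $Z$ outside $T$. Last, for $k=1,\dots,n$, come $s_k^+$, adjacent to $s_{k-1}^\pm$, and $s_k^-$, adjacent to $z^\pm$. Each new vertex is joined once to each member of a set of pairwise nonadjacent vertices. So $Y$ is nonpositively curved. For $1\leq k\leq n$, the complete sets of neighbors are
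\begin{equation}\label{link}
s_k^+:\ \{s_{k-1}^+,s_{k-1}^-,s_{k+1}^+\},\qquad s_k^-:\ \{z^+,z^-,s_{k+1}^+\},
\end{equation}
where $s_{n+1}^+$ is to be omitted.

By (F3), the following are convex in $X$: the complexes $\widetilde Z$ and $P$, the lines covering $z$ or $s_k$, and the planes covering the tori in (3). We call these planes \emph{$b$-planes}. Every vertex lies in one, by Proposition~\ref{base}(1). If $c$ is a loop at the image of a vertex $p\in X$, then $pc^t$ denotes the endpoint of the lift of $c^t$ from $p$.

\begin{defn}
For $1\leq k\leq n$ and a set $I$ of even integers, let $\gamma_{k,I}$ be the bi-infinite path with $\gamma_{k,I}(0)=\tilde o$ whose edge $[i,i+1]$ is $s_k$ for $i\in I$ and $u$ otherwise.
\end{defn}

The two half-edges of $\gamma_{k,I}$ at each vertex are distinct and nonadjacent. So it is a geodesic in both metrics, and its image is convex.

We begin with the upper bound, which is a comb argument as in \cite{BT1}. Give each edge $e$ a weight $w_e(r)$. It is $r^kf(r)$ for $e=s_k$ with $k\geq1$, it is $r$ for $u$ and the edges of $Z$ outside $T$, and it is $1$ for all other edges.

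\begin{prop}\label{upper}
Let $\omega$ be a geodesic of length $r\geq1$ from $p$ to $x$. Then $x$ is joined to $pz^r$ by a path that avoids $B(p,r)$ and has length $O\bigl(\sum_{e\in\omega}w_e(r)\bigr)$, with a constant depending only on $Y$.
\end{prop}

\begin{proof}
Consider the following statement about an edge $e$ of $Y$.
\begin{enumerate}
\item[$(*)$] If a lift of $e$ runs from $q$ to $q'$ and $r\ge1$, then $qz^r$ and $q'z^r$ are joined by a path of length $O(w_e(r))$ that avoids $B(q,r-1)$.
\end{enumerate}

We first show that $(*)$ for the edges of $\omega$ implies the proposition for $\omega$. By (F2), the distance from $p$ increases along one of the two $z$-rays from $x$. Follow it to $xz^{\pm3r}$. If the sign is negative, continue to $xz^{3r}$ by a path of length $12r$ in a $b$-plane, avoiding $B(x,3r)$. Apply $(*)$ with $3r$ in place of $r$ to the successive edges of $\omega$, arriving at $pz^{3r}$. Then follow the $z$-line to $pz^r$. This path avoids $B(p,r)$ and has the required length.

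It remains to prove $(*)$. For a $T$-edge, a $b$-loop or a loop $z$, the vertices $qz^r$ and $q'z^r$ are joined by an edge. For $u$ and the other edges $e$ of $Z$, go in a $b$-plane from $qz^r$ to $qb_e^r$, cross one edge to $q'(b_e')^r$, and go in a $b$-plane to $q'z^r$. This can be done with $4r+1$ edges.

For $e=s_k$ we use induction on $k$, and we may assume $q=\tilde o$. An edge joins $q'z^r$ to $qs_{k-1}^r$. If $k=1$, go from $qs_0^r$ to $\eta(r)$ along two sides of an $r\times r$ square in $P$. Then apply the proposition to $\eta|_{[0,r]}$, whose edges lie in $\widetilde Z$. By Proposition~\ref{base}(2) the length is $O(rf(r))$. If $k\geq2$, apply the proposition to the geodesic labeled $s_{k-1}^r$. The length is $O(r\cdot r^{k-1}f(r))$.
\end{proof}

For the lower bound, let $p$ be a lift of $o$ and let $1\leq k\leq n$. Define $F_k(r)$ to be the infimal length of a path that avoids $B(p,r)$, starts behind $s_k^+$ at $p$, and ends at a vertex $y$ with $\dir_p(y)=\{z^+\}$ or $\{z^-\}$. This does not depend on $p$. Put $F_0=f$ and $F_{n+1}=\infty$.

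\begin{lem}\label{recursion}
For $1\leq k\leq n$ we have $F_k(r)\gtrsim\min\{F_{k+1}(r/2),\ rF_{k-1}(r/2)\}$.
\end{lem}

\begin{proof}
Let $r$ be large. Let $\sigma$ be a path as in the definition of $F_k(r)$, with center $\tilde o$ and last vertex $y$. Let $D=P$ if $k=1$, and let $D$ be the $s_{k-1}$-line through $\tilde o$ if $k\geq2$. In both cases $D$ contains $s_{k-1}^\pm$ at each of its vertices over $o$. Let $\pi$ be the projection to $D$.

Call a vertex $x$ \emph{far} if $d(\tilde o,\pi(x))\geq r/2$, and \emph{high} if it is behind $s_k^+$ at some vertex of $D$. By \eqref{link}, a ladder on $D$ with first rung $s_k^+$ runs along an $s_{k-1}$-line, and all its rungs are $s_k^+$. So, by Lemma~\ref{ladder}(1), a high vertex $x$ is behind $s_k^+$ at $\pi(x)$.

The first vertex of $\sigma$ is high. The last has $\pi(y)=\tilde o$ and is neither far nor high. Let $x$ be the last vertex that is far or high, let $x'$ be the next one, and let $\sigma'$ be the subpath from $x'$ to $y$.

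\smallskip
\emph{Case 1: $x$ is not far.} Put $p=\pi(x)$. Then $\sigma$ avoids $B(p,r/2)$. The vertex $x$ is behind $s_k^+$ at $p$ and $x'$ is not, so $\dir_p(x')=\dir_p(x)\setminus\{s_k^+\}$. By (F4) this set consists of a neighbor of $s_k^+$, and that neighbor is not in $D$. Therefore $k<n$ and $\dir_p(x')=\{s_{k+1}^+\}$.

We claim that $\dir_p$ equals $\{z^+\}$ or $\{z^-\}$ at some vertex of $\sigma'$. If $p=\tilde o$, then $y$ is such a vertex. Otherwise $\dir_p(y)$ contains a half-edge of $D$. Let
\[U=\{s_l^+: l>k\}\cup\{s_l^-: l\geq k\}.\]
By \eqref{link}, the only half-edges outside $U$ adjacent to $U$ are $s_k^+$ and $z^\pm$. So no half-edge of $D$ belongs to $U$ or is adjacent to it, and $\dir_p(y)$ misses $U$. Since $\sigma'$ has no high vertex, Lemma~\ref{exit} proves the claim. Hence $\abs\sigma\geq F_{k+1}(r/2)$.

\smallskip
\emph{Case 2: $x$ is far and $k\geq2$.} At least $r/2-2$ vertices $p$ of the line $D$ lie strictly between $\pi(x')$ and $\tilde o$. For each of them, Lemma~\ref{cut} gives a subpath of $\sigma'$ with one end behind $s_{k-1}^-$ and the other behind $s_{k-1}^+$ at $p$. It avoids $B(p,r/2)$ and has no high vertex. By \eqref{link} and Lemma~\ref{exit} with $U=\{s_{k-1}^-\}$, it has a vertex where $\dir_p$ is $\{z^+\}$ or $\{z^-\}$. So its length is at least $F_{k-1}(r/2)$. Summing gives $\abs\sigma\gtrsim rF_{k-1}(r/2)$.

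\smallskip
\emph{Case 3: $x$ is far and $k=1$.} No vertex of $\sigma'$ is far, so all of them have distance greater than $r/2$ from $P$. Also $\abs{\sigma'}\geq d(\pi(x'),\tilde o)\geq r/2-1$. We can thus cut $\sigma'$ into $N$ subpaths of length at most $r/2$, where $1\le N\lesssim\abs{\sigma'}/r$.

Let $x_1,x_2$ be the ends of one of them. By Lemma~\ref{ladder}, $\pi(x_1)$ and $\pi(x_2)$ are the ends of the side of a ladder on $P$, and $x_1$ is behind its first rung $e$. As $x_1$ is not high, $e\neq s_1^+$. If the side has positive length, then $e$ is adjacent to a half-edge of $Z$. This leaves three possibilities.
\begin{itemize}
\item The rung $e$ is a half-edge of $Z$. Then the ladder lies in $\widetilde Z$, because no added square has a corner with both half-edges in $Z$.
\item The rung $e$ is $z^\pm$. Then all rungs are $z$-edges and the side consists of $T$-edges.
\item The rung $e$ belongs to a $b$-loop. Then so does the next rung. That rung is adjacent to only one half-edge of $Z$, so the side has length one.
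\end{itemize}
By Proposition~\ref{base}(3), and since $f$ is $1$-Lipschitz, the values of $f(d(\tilde o,\pi(\cdot)))$ at $x_1$ and $x_2$ differ by at most $A+1$. Therefore $f(r/2-1)\leq f(0)+(A+1)N$. It follows that $\abs\sigma\gtrsim rf(r/2)=rF_0(r/2)$.
\end{proof}

\begin{lem}\label{corner}
For $1\leq k\leq n$ we have $F_k(r)\gtrsim r^kf(r)$.
\end{lem}

\begin{proof}
We show by induction on $l\geq0$ that $F_k(r)\gtrsim\min\{r^kf(r),r^l\}$ for all $0\leq k\leq n+1$. This is clear for $k=0$ and $k=n+1$. It holds for $l=0$ because $F_k\geq1$ when $k\geq1$. Assume it for $l$. For $k=n,n-1,\dots,1$ in turn, Lemma~\ref{recursion} gives
\[F_k(r)\gtrsim\min\bigl\{r^{k+1}f(r),\ r^{l+1},\ r\cdot r^{k-1}f(r),\ r\cdot r^l\bigr\},\]
which is the statement for $l+1$. Since $f(r)\lesssim r$, the case $l=n+1$ proves the lemma.
\end{proof}

\begin{prop}\label{lower}
Let $\gamma=\gamma_{k,I}$ and $t\in\ZZ$. If a path $\sigma$ joins $\gamma(-\infty,t-r]$ to $\gamma[t+r,\infty)$ and avoids $B(\gamma(t),r)$, then
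\[\abs\sigma\gtrsim r^2+\bigl|I\cap[t-r/2,t+r/2]\bigr|\,r^kf(r),\]
uniformly in $t$. The geodesic $\gamma$ is Morse.
\end{prop}

\begin{proof}
For $\abs{i-t}\leq r/2$, let $\sigma_i$ be the subpath given by Lemma~\ref{cut}, and put $p=\gamma(i)$. Then $\sigma_i$ avoids $B(p,r/2)$. Let $e,e'$ be the half-edges of $\gamma$ at $p$, named so that $e$ belongs to $u$. Let $U$ consist of $e$ and its two neighbors, which belong to a $b$-loop. The only half-edges outside $U$ adjacent to $U$ are $z^\pm$. So $\dir_p$ misses $U$ at the end of $\sigma_i$ behind $e'$. By Lemma~\ref{exit}, $\sigma_i$ has a vertex $y$ with $\dir_p(y)=\{z^+\}$ or $\{z^-\}$.

The end of $\sigma_i$ behind $e$ is not behind $z^\pm$, by (F4). Lemma~\ref{ladder}(2) with $D=\{p\}$ shows that its distance from $y$ is at least $r/2$. Thus $\abs{\sigma_i}\geq r/2$. If $i\in I$, then $e'=s_k^+$, and so $\abs{\sigma_i}\geq F_k(r/2)$ as well. Summing and applying Lemma~\ref{corner} proves the estimate.

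The \emph{lower divergence} of $\gamma$ is the infimum, over all choices of center on $\gamma$, of the divergence about that center. We have shown that it is at least quadratic. By Charney--Sultan \cite[Theorem 2.14]{CS}, a geodesic in a $\CAT(0)$ space with superlinear lower divergence is Morse.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mp}]
Let $\kappa(r)=\abs{I\cap[-r,r]}$. Proposition~\ref{upper}, applied to both halves of $\gamma_{k,I}$, and Proposition~\ref{lower} give
\[r^2+\kappa(r/2)\,r^kf(r)\lesssim\Div_{\gamma_{k,I}}(r)\lesssim r^2+\kappa(r)\,r^kf(r)\]
for integers $r$. For $I=\emptyset$ the divergence is $\asymp r^2$. For $I=\{2\lceil i^{1/\tau}\rceil: i\geq1\}$ we have $\kappa(r)\asymp r^\tau$, and the divergence is $\asymp r^2+r^{k+\tau}f(r)$. This is $\asymp r^{k+\tau}f(r)$ as soon as the latter function is at least quadratic. The last assertion of the proposition is to be read under this condition, which is automatic for $k\geq2$ and holds in our application below.

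The geodesic $\gamma_{n,2\ZZ}$ is an axis of $s_nu\in\pi_1(Y,o)$, and its divergence is $\asymp r^{n+1}f(r)$.

All weights are $O(r^nf(r))$. By Proposition~\ref{upper}, any two vertices at distance $r$ from $\tilde o$ are joined, through $\tilde oz^r$, by a path of length $O(r^{n+1}f(r))$ avoiding $B(\tilde o,r)$. Proposition~\ref{lower}, applied to $\gamma_{n,2\ZZ}$ with radius $\epsilon r$, gives the matching lower bound. So $\Delta_\epsilon(r)\asymp r^{n+1}f(r)$ for each $0<\epsilon\leq1/2$. Remark~\ref{metric} completes the proof.
\end{proof}

Theorem~\ref{logs} follows from Proposition~\ref{mp} with $n=m-1$ and the last two machines of Lemma~\ref{program}.

\begin{proof}[Proof of the Main Theorem]
(1)$\Rightarrow$(2). Write $\alpha=n+1+\beta$ with $n\geq1$ an integer and $0\leq\beta<1$. If $\beta=0$, let $f\equiv1$. Otherwise take $f=f_M\asymp r^\beta$ from Lemma~\ref{program}. Proposition~\ref{mp} gives (a), (b), and the case $s=2$ of (c). For $2<s\leq\alpha$, put $k=\lceil s-\beta\rceil-1$ and $\tau=s-\beta-k$. Then $1\leq k\leq n$ and $0<\tau\leq1$, and the corresponding geodesic has divergence $\asymp r^2+r^{k+\tau}f(r)\asymp r^s$. This gives (c).

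(2)$\Rightarrow$(3) is immediate.

(3)$\Rightarrow$(1). Let $G$ be the group, and let $g\in G$ translate the geodesic $\gamma$. Since $\alpha>1$, we have $\Div_\gamma(r)\asymp r^\alpha$. A group acting properly and cocompactly on a $\CAT(0)$ cube complex is automatic \cite{NR,Sw}. An automatic group has unique normal forms that are uniform quasi-geodesics and can be computed from any word in quadratic time \cite[Theorems 2.3.10, 2.5.1 and 3.3.4]{Ep}. Let $\|x\|$ be the length of the normal form of $x\in G$. It agrees with the distance from $\gamma(0)$ to $x\gamma(0)$ up to multiplicative and additive constants.

For $\epsilon>0$, let $S$ be the set of pairs $(n,k)$ such that some path of length at most $k$ in the Cayley graph joins $g^{-n}$ to $g^n$ through vertices $x$ with $\|x\|\geq\epsilon n$. For rational $\epsilon$ this set is in NP, with the path as certificate.

The orbit map is a quasi-isometry. Transferring a nearly shortest detour from $g^{-n}\gamma(0)$ to $g^n\gamma(0)$ to the Cayley graph shows that, if $\epsilon$ is small and $A$ is large, then $(n,k)\in S$ for all large $n$ and all $k\geq An^\alpha$. Conversely, let $(n,k)\in S$ with $n$ large. We obtain a path of length $O(k)$ between the two halves of $\gamma$ outside a ball of radius $cn$ about $\gamma(0)$, where $c>0$ is a constant. Projection onto the closed ball does not increase $\CAT(0)$ length, so $k\gtrsim\Div_\gamma(cn)\gtrsim n^\alpha$. After changing $S$ for finitely many values of $n$, we conclude that $\alpha$ is certifiable.
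\end{proof}

\end{document}
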